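\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf1}
\newcommand{\Cat}{\mathcal C}
\newcommand{\Ind}{\mathcal I}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ba}{\mathbf a}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\qdim}{\operatorname{qdim}}
\newcommand{\glob}{\operatorname{glob}}
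\newcommand{\FP}{\operatorname{FPdim}}
\numberwithin{equation}{section}

\title[Integer-graded superalgebras of rational global dimension]{Integer-graded vertex operator superalgebras of rational global dimension are purely even}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a strongly rational integer-graded vertex operator superalgebra with nonzero odd part has irrational global dimension, at least $(5+\sqrt5)/2$, and has a parity-twisted module of negative conformal weight. The bound is attained. Dong, Sun and Wang had excluded the holomorphic case, in which the global dimension is one. We first bound the character of a fusion product from below, using a linear form of Pl\"unnecke's inequality. We then deduce that every strongly rational VOA has a unique irreducible module of minimal conformal weight, as conjectured by Arakawa, van Ekeren and Moreau, and that its quantum dimensions are always the Frobenius--Perron dimensions.
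\end{abstract}

\maketitle

\section{Introduction}
\renewcommand{\thetheorem}{\arabic{theorem}}

The spin--statistics theorem ties the parity of a quantum field to its spin. For a vertex operator superalgebra (VOSA), it predicts that the odd vectors are those of conformal weight in $\frac12+\Z$. Unitarity enforces this rule \cite[Proposition~3.3]{KMP}, but the axioms do not. Affine superalgebras, for instance, have odd vectors of weight one. It is natural to ask which conditions on the representation theory restore the rule.

We call a VOA or VOSA \emph{strongly rational} if it is simple, self-contragredient, rational, $C_2$-cofinite and of CFT-type. Van Ekeren and Rodr\'iguez Morales \cite{EM} studied the holomorphic integer-graded case and ruled out odd vectors at central charges $8$ and $16$. Dong, Sun and Wang \cite[Theorem~1]{DSW} have now ruled them out at every central charge. They show that the even part would have only simple currents as irreducible modules, and that nonvacuum simple currents have positive conformal weight. The first step depends on holomorphicity.

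In this paper we treat all strongly rational integer-graded VOSAs. Write $\ch M(q)=\sum_\lambda q^\lambda\dim M_\lambda$ for the graded dimension of a module, counted without signs. Following \cite{DJX}, define the \emph{quantum dimension} and the \emph{global dimension} by
$$
 \qdim_VM=\lim_{q\uparrow1}\frac{\ch M(q)}{\ch V(q)},
 \qquad \glob(V)=\sum_M(\qdim_VM)^2.
$$
The sum runs over the irreducible untwisted modules up to parity reversal.

\begin{theorem}\label{thm:main}
Let $V$ be a strongly rational integer-graded VOSA. The quantum dimensions of its irreducible untwisted modules exist. If $V$ has nonzero odd part, then the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Some parity-twisted module has lowest conformal weight strictly below that of every irreducible untwisted module. In particular, this weight is negative.
\item The number $\glob(V)$ is irrational.
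\item We have $\glob(V)\geq(5+\sqrt5)/2$.
\end{enumerate}
Equality in \textup{(iii)} holds for $V=L_1(\mathfrak{osp}(1|2))$.
\end{theorem}

A holomorphic $V$ has $\glob(V)=1$, so each of (ii) and (iii) contains the theorem of Dong, Sun and Wang. Theorem~\ref{thm:half} extends the result to $\frac12\Z$-gradings with arbitrary parities, provided that the even integer-weight subalgebra is strongly rational.

The proof rests on a second main result, which concerns ordinary VOAs. We write $h_M$ for the lowest conformal weight of $M$ and $\FP$ for the Frobenius--Perron dimension.

\begin{theorem}\label{thm:PF}
Let $A$ be a strongly rational VOA.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is an irreducible $A$-module $O$ such that $h_O<h_M$ for every irreducible $M\not\cong O$. Its column in the modular $S$-matrix is strictly positive.
\item The lowest weight space of $O$ is one-dimensional.
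\item For every irreducible $M$, the limit $\qdim_AM$ exists and equals $\FP M$.
\end{enumerate}
\end{theorem}

Gannon \cite[Section~3]{Gannon} showed that the minimal weight is attained by the module with positive $S$-column, and noted that uniqueness was not known. Arakawa, van Ekeren and Moreau \cite[Conjecture~2.3]{AEM} conjectured uniqueness and verified it for exceptional $W$-algebras. Part (i) proves their conjecture for VOAs of CFT-type. Part (iii) was known under the assumption that all nonvacuum weights are positive \cite{DJX}, and more generally under the assumption of the conjecture \cite[Proposition~2.4]{AEM}.

\begin{corollary}\label{cor:positive}
For a strongly rational VOA $A$, the following are equivalent:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Rep(A)$ is pseudo-unitary;
\item all irreducible modules have positive categorical dimension;
\item $h_M\geq0$ for every irreducible $M$;
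\item $h_M>0$ for every irreducible $M\not\cong A$.
\end{enumerate}
\end{corollary}

The implication from (d) to (b) is due to Dong, Jiao and Xu \cite{DJX}. For the implication from (b) to (c), see Gannon and Rayhaun \cite[Proposition~2.5]{GR}. Strict positivity was obtained for pointed categories in \cite[Corollary~5.3]{DSW}.

Both theorems come from one inequality. Let $X$ and $N$ be irreducible $A$-modules and let $k\geq2$. We show that there is a constant $C$ such that
\begin{equation}\label{eq:growth}
 \left(\frac{\ch(X\boxtimes N)(q)}{\ch N(q)}\right)^{k}
 \geq q^{C}\dim\Hom_A(X^{\boxtimes k},A),\qquad 0<q<1.
\end{equation}
Letting $q\uparrow1$ and then $k\to\infty$ bounds the ratio of characters from below by $\FP X$. A Perron--Frobenius argument turns these bounds into equalities.

To prove \eqref{eq:growth}, we convert correlation functions with $k$ insertions of $X$ into single-valued functions without poles on the diagonals. This is a matrix version of the normalization of four-point functions in \cite[Lemma~5.1]{DSW}. The Laurent coefficients of these functions behave like products of $k$ commuting operators, so their span obeys a Pl\"unnecke inequality. Our proof of that inequality adapts Petridis' argument for sumsets \cite{Petridis}; linear versions for division rings and algebras are due to Lecouvey \cite{Lecouvey}. The operator product expansion supplies the opposing lower bound.

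Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:descent} shows that the even part of $V$ is strongly rational. Sections~\ref{sec:plunnecke} and~\ref{sec:growth} establish \eqref{eq:growth}. Section~\ref{sec:minimal} proves Theorem~\ref{thm:PF} and Corollary~\ref{cor:positive}, and as a byproduct extends M\"oller's positivity conjecture to nonholomorphic VOAs. Theorem~\ref{thm:main} is proved in Section~\ref{sec:spin}.

\renewcommand{\thetheorem}{\thesection.\arabic{theorem}}
\section{Modules, fusion and correlation functions}\label{sec:prelim}

Our conventions for superalgebras are those of \cite[Section~2]{DSW}. In particular, module maps are even, and rationality refers to admissible untwisted modules. In this section $A$ is a strongly rational VOA.

\subsection{Modular data}

Let $M_0=A,M_1,\ldots,M_s$ be the irreducible modules. Their weights are rational. The characters $\chi_i(\tau)=q^{-c/24}\ch M_i(q)$, where $q=e^{2\pi i\tau}$, converge on the upper half-plane and satisfy
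\begin{equation}\label{eq:S}
 \chi_i(-1/\tau)=\sum_jS_{ij}\chi_j(\tau),
\end{equation}
where $S$ is defined by the torus one-point functions \cite{Zhu}.

We use the following results of Huang \cite{HuangV,Huang}. The category $\Rep(A)$ is modular, with twist $\theta=e^{2\pi iL(0)}$. The matrix $S$ is symmetric, and $S^2$ is the permutation matrix of contragredience. The ratio $S_{ij}/S_{00}$ is the Hopf link invariant of $M_i$ and $M_j$. In particular, the categorical dimension $d_{M_i}=S_{i0}/S_{00}$ is a nonzero real number. Finally, the maps $M_i\mapsto S_{ij}/S_{0j}$ are the distinct characters of the fusion ring.

The Frobenius--Perron dimension is the only character that is positive on all irreducible modules \cite[Section~3.3]{EGNO}. Hence there is a unique index $o$ with
\begin{equation}\label{eq:o}
 \FP M_i=S_{io}/S_{0o}\qquad\text{for all }i.
\end{equation}
We \emph{define} $O=M_o$. It is self-contragredient because $\FP$ is invariant under duality. Therefore
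\begin{equation}\label{eq:global}
 \sum_id_{M_i}^2=S_{00}^{-2},\qquad
 \FP\Rep(A):=\sum_i(\FP M_i)^2=S_{0o}^{-2}.
\end{equation}
The category is \emph{pseudo-unitary} if these two numbers agree. Since $|d_M|\leq\FP M$, this means that $|d_M|=\FP M$ for every irreducible $M$. The number $\FP\Rep(A)$ is an algebraic integer. If it is rational, then $\Rep(A)$ is pseudo-unitary by \cite[Proposition~8.24]{ENO}.

\begin{lemma}\label{lem:powers}
For an irreducible module $X$, put $r_k=\dim\Hom_A(X^{\boxtimes k},A)$. Then $\limsup_kr_k^{1/k}\geq\FP X$.
\end{lemma}

\begin{proof}
Let $X=M_i$ and $\lambda_j=S_{ij}/S_{0j}$. The Verlinde formula gives $\sum_kr_kt^k=\sum_jS_{0j}^2/(1-\lambda_jt)$. All the numerators are positive, so this function has a pole at $t=1/\lambda_o$.
\end{proof}

\subsection{Correlation functions}\label{sec:correlation}

Fix irreducible modules $X,N$ and an integer $k\geq2$. Let $\Omega$ be the set of points of $(\C^\times)^k$ with distinct coordinates, and let $\widetilde\Omega$ be its universal cover. For $\xi=w'\otimes a_1\otimes\cdots\otimes a_k\otimes w$ in $N'\otimes X^{\otimes k}\otimes N$, consider the products of intertwining operators
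$$
 \Psi(\xi;z)=\langle w',\Y_1(a_1,z_1)\cdots\Y_k(a_k,z_k)w\rangle,
 \qquad |z_1|>\cdots>|z_k|>0.
$$
They converge and continue analytically to $\widetilde\Omega$. Let $E$ be the space they span, as linear maps from $N'\otimes X^{\otimes k}\otimes N$ to holomorphic functions on $\widetilde\Omega$. Let $\Y$ denote the canonical intertwining operator of type $\binom{X\boxtimes N}{X\ N}$.

The convergence, associativity and commutativity of intertwining operators \cite{HuangGR,HuangDE}, stated for several insertions in \cite[Section~2]{Gui}, give the following facts.

\begin{enumerate}[label=(C\arabic*),leftmargin=*]
\item The space $E$ is finite-dimensional and stable under deck transformations. For homogeneous $\xi$, the function $\Psi(\xi;z)$ is homogeneous in $z$ of degree $\delta(\xi)=\wt w'-\wt w-\sum_i\wt a_i$.

\item Fix $i$, and fix the coordinates $z_l$, $l\neq i$, with distinct nonzero absolute values. Near $z_i=0$, every branch of $\Psi\in E$ is a convergent series $\psi(\Y(a_i,z_i)w)$. Here $\psi$ is a linear functional on $X\boxtimes N$, applied coefficientwise, which does not depend on $a_i$ or $w$. Near $z_i=z_j$, every branch has an expansion of the same kind in terms of an intertwining operator of type $\binom{X\boxtimes X}{X\ X}$ applied to $a_i$ and $a_j$, in the variable $z_i-z_j$.

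\item Consider the operators
$$
 \Phi(\ba;y)=\Y_1(a_1,y_1)\cdots\Y_{k-1}(a_{k-1},y_{k-1})a_k,
$$
where $|y_1|>\cdots>|y_{k-1}|>0$, with values in the algebraic completion of $A$. They span a space of dimension $r_k$. For $\Phi$ in this space, the iterate
$$
 \langle w',Y_N(\Phi(\ba;z_1-z_k,\ldots,z_{k-1}-z_k),z_k)w\rangle
$$
converges absolutely for $|z_k|>|z_1-z_k|>\cdots>|z_{k-1}-z_k|>0$, and is a branch of an element of $E$.
\end{enumerate}

Put $h_{\min}=\min_ih_{M_i}$. The exponents in (C2) are rational with bounded denominators. They are at least $h_{\min}-\wt a_i-\wt w$ at $z_i=0$, and at least $h_{\min}-\wt a_i-\wt a_j$ at $z_i=z_j$. It will be essential that the second bound does not involve $w$ or $w'$.

\section{Rationality of the even subalgebra}\label{sec:descent}

The following statement is proved for holomorphic $V$ in \cite[Proposition~4]{DSW}.

\begin{proposition}\label{prop:descent}
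The even part $U$ of a strongly rational integer-graded VOSA $V$ is strongly rational.
\end{proposition}

\begin{proof}
We may assume that the odd part $F$ is nonzero. We start from \cite[Corollary~3.5 and Lemma~4.1]{DSW}, whose proofs do not use holomorphicity. They show that $U$ is simple, self-contragredient, $C_2$-cofinite and of CFT-type, and that $F\boxtimes F\cong U$. They also decompose the braided category $\Cat$ of grading-restricted generalized $U$-modules as $\Cat_+\oplus\Cat_-$, according to the sign of the monodromy with $F$. Here $U\in\Cat_+$. The category $\Cat$ has finitely many simple objects, its objects have finite length, and its tensor product is right exact.

We first show that $U$ is projective. Let $\pi:P\to U$ be an epimorphism, where we may assume $P\in\Cat_+$. Induction \cite[Theorems~3.14--3.15]{CKL} gives an admissible untwisted $V$-module with even part $P$ and odd part $F\boxtimes P$, together with a surjection onto $V$ extending $\pi$. This surjection splits because $V$ is rational. The even part of a splitting is a section of $\pi$.

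Now let $X\in\Cat$ be simple. The duality $\Hom(X'\boxtimes X,U)\cong\End(X')$ of \cite[Theorem~2.12]{ALSW} gives an epimorphism $X'\boxtimes X\to U$. Hence $U$ is a direct summand of $X'\boxtimes X$. Let $b$ be the largest length of $X\boxtimes P$ with $P$ simple. By right exactness, $X^{\boxtimes n}$ has length at most $b^n$, so $\dim\End(X^{\boxtimes n})\leq b^{2n}<n!$ for large $n$. Etingof and Penneys \cite[Theorem~1.1]{EP} prove that an indecomposable object with these two properties has a dual $X^*$.

It follows that $\Hom(X,-)\cong\Hom(U,X^*\boxtimes-)$ is right exact. Thus every simple object is projective and $\Cat$ is semisimple. By \cite[Proposition~4.16]{McRorb}, $U$ is rational.
\end{proof}

The passage from a projective vacuum module to rationality is also used in \cite[Section~3]{DJX2}.

\section{A linear Pl\"unnecke inequality}\label{sec:plunnecke}

Fix $0<q<1$. For a real-graded vector space $H$ of countable dimension, put $|H|=\sum_\lambda q^\lambda\dim H_\lambda\in[0,\infty]$.

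Let $N_0\neq0$ be a finite-dimensional graded space, and let $Z$ be a graded space of countable dimension with finite-dimensional homogeneous components. Let $T:N_0\otimes Z\to H$ be a degree-preserving linear map. For a graded subspace $W\subseteq N_0$, define
$$
 Q_k(W)=(W\otimes Z^{\otimes k})/(K_1+\cdots+K_k).
$$
Here $K_i$ is the kernel of $T$ acting on $W$ and the $i$th copy of $Z$, tensored with the remaining copies of $Z$. In particular, $Q_0(W)=W$.

\begin{lemma}\label{lem:plunnecke}
If $|H|<\infty$, there is a nonzero graded subspace $W\subseteq N_0$ such that
$$
 |Q_k(W)|\leq\bigl(|H|/|N_0|\bigr)^k\,|W|\qquad\text{for all }k\geq0.
$$
\end{lemma}

\begin{proof}
The nonzero graded subspaces of $N_0$ form a finite disjoint union of products of Grassmannians. On this compact space $|W|$ is locally constant and $|T(W\otimes Z)|$ is lower semicontinuous. We may therefore choose $W$ minimizing $R=|T(W\otimes Z)|/|W|$. Then $R\leq|H|/|N_0|$, and
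\begin{equation}\label{eq:minimal}
 |T(W^\circ\otimes Z)|\geq R\,|W^\circ|
 \qquad\text{for every graded }W^\circ\subseteq W.
\end{equation}
It suffices to prove $|Q_k(W)|\leq R\,|Q_{k-1}(W)|$ for $k\geq1$.

Choose a homogeneous basis $b_1,b_2,\ldots$ of $Z^{\otimes(k-1)}$, and let $B_j$ be the span of $b_1,\ldots,b_j$. Let $F_j$ be the image of $W\otimes B_j$ in $Q_{k-1}(W)$, and let $G_j$ be the image of $W\otimes B_j\otimes Z$ in $Q_k(W)$. The subspace
$$
 W_j=\{w\in W:[w\otimes b_j]\in F_{j-1}\}
$$
is graded, and $|F_j/F_{j-1}|=q^{\deg b_j}(|W|-|W_j|)$.

Consider the surjection
$$
 W\otimes Z\longrightarrow G_j/G_{j-1},\qquad
 w\otimes\zeta\longmapsto[w\otimes b_j\otimes\zeta].
$$
It kills the kernel of $T$, by the relations $K_k$. It also kills $W_j\otimes Z$, because $Q_k(W)$ is a quotient of $Q_{k-1}(W)\otimes Z$. Hence \eqref{eq:minimal} gives
$$
 |G_j/G_{j-1}|
 \leq q^{\deg b_j}\bigl(|T(W\otimes Z)|-|T(W_j\otimes Z)|\bigr)
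 \leq R\,|F_j/F_{j-1}|.
$$
Summing over $j$ finishes the proof.
\end{proof}

\section{Growth of characters under fusion}\label{sec:growth}

We keep the notation of Section~\ref{sec:correlation}.

\begin{proposition}\label{prop:growth}
Let $X,N$ be irreducible modules of a strongly rational VOA $A$, and let $k\geq2$. There is a real number $C$ such that \eqref{eq:growth} holds for all $0<q<1$.
\end{proposition}

We may assume that $r=r_k$ is positive. Fix a basis $\Psi_1,\ldots,\Psi_m$ of $E$, and let $\mathbb K$ be the field of meromorphic functions on $\widetilde\Omega$. We first find many independent correlation functions.

\begin{lemma}\label{lem:rank}
There is a finite-dimensional graded subspace $X_0\subseteq X$ with the following property. Let $w_1,\ldots,w_p\in N$ and $w'_1,\ldots,w'_p\in N'$ satisfy $\langle w'_j,w_l\rangle=\delta_{jl}$, and let $W\subseteq N$ be a subspace containing the $w_l$. Then the linear maps
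$$
 \Psi_\beta(w'_j\otimes-):X_0^{\otimes k}\otimes W\longrightarrow\mathbb K,
 \qquad 1\leq\beta\leq m,\quad1\leq j\leq p,
$$
span a $\mathbb K$-vector space of dimension at least $rp$.
\end{lemma}

\begin{proof}
Choose a basis $\Phi_1,\ldots,\Phi_r$ of the space in (C3), and fix a point $y$ of its domain. Let $\lambda_\alpha(\ba)$ be the coefficient of $\one$ in $\Phi_\alpha(\ba;y)$.

We claim that the functionals $\lambda_\alpha$ on $X^{\otimes k}$ are linearly independent. Suppose that a combination $\Phi$ of the $\Phi_\alpha$ has vanishing vacuum coefficient at $y$. By the commutator formula, the vectors of $A'$ that annihilate $\Phi(\ba;y)$ for all $\ba$ form a submodule. This submodule is nonzero and $A'$ is irreducible, so $\Phi(-;y)=0$. The $L(-1)$-derivative property then gives $\Phi=0$, which proves the claim.

Choose homogeneous decomposable tensors $\ba_1,\ldots,\ba_r$ for which the matrix $(\lambda_\alpha(\ba_\eta))$ is invertible. Let $X_0$ be the span of their factors. Let $\Theta_\alpha\in E$ be the iterate attached to $\Phi_\alpha$ in (C3), and put
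$$
 z(\varepsilon)=(1+\varepsilon y_1,\ldots,1+\varepsilon y_{k-1},1).
$$
For small $\varepsilon>0$, the $L(0)$-grading gives a convergent power series
$$
 \varepsilon^{\wt\ba_\eta}\,\Theta_\alpha(w'_j\otimes\ba_\eta\otimes w_l;z(\varepsilon))
 =\sum_{n\geq0}\varepsilon^n
 \langle w'_j,Y_N(\Phi_\alpha(\ba_\eta;y)_n,1)w_l\rangle,
$$
where the subscript $n$ denotes the component in $A_n$. Since $A_0=\C\one$, the constant term is $\lambda_\alpha(\ba_\eta)\delta_{jl}$. Thus the square matrix with rows $(\alpha,j)$ and columns $(\eta,l)$ is invertible for small $\varepsilon$. Its $rp$ rows are therefore independent over $\mathbb K$.
\end{proof}

Next we set up the data for Lemma~\ref{lem:plunnecke}. Let $Z=X_0\otimes\C[t^{\pm1}]$, where $a(n)=a\otimes t^n$ has degree $\wt a+n$. Define a graded space $H$ by
$$
 H_\mu=\bigoplus_{\nu\leq\mu}(X\boxtimes N)_\nu,\qquad\mu\in h_X+h_N+\Z.
$$
A vector of weight $\nu$ contributes at most $q^\nu/(1-q)$ to $|H|$, so
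\begin{equation}\label{eq:H}
 |H|\leq\frac{\ch(X\boxtimes N)(q)}{1-q}.
\end{equation}
Write $\Y(a,z)w=\sum_{u\in\Q}\Y_u(a,w)z^u$. The coefficient $\Y_u(a,w)$ has weight $\wt w+\wt a+u$. Hence
$$
 T(w\otimes a(n))=\sum_{u\leq n}\Y_u(a,w)\in H_{\wt w+\wt a+n}
$$
defines a degree-preserving map $T:N\otimes Z\to H$. We define $K_i\subseteq N\otimes Z^{\otimes k}$ as in Section~\ref{sec:plunnecke}.

Let $f$ be a linear map from $X_0^{\otimes k}\otimes N$ to the holomorphic functions on $(\C^\times)^k$. It determines a functional $[f]$ on $N\otimes Z^{\otimes k}$, whose value on $w\otimes a_1(n_1)\otimes\cdots\otimes a_k(n_k)$ is the coefficient of $z_1^{n_1}\cdots z_k^{n_k}$ in the Laurent expansion of $f(\ba\otimes w)$.

\begin{lemma}\label{lem:normalization}
There are a matrix $(g_{\gamma\beta})\in\mathrm{GL}_m(\mathbb K)$ and rational numbers $c_1,\ldots,c_m$ such that $f_\gamma=\sum_\beta g_{\gamma\beta}\Psi_\beta$ has the following properties.
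\begin{enumerate}[label=\textup{(\alph*)}]
\item For homogeneous $\xi\in N'\otimes X_0^{\otimes k}\otimes N$, the function $f_\gamma(\xi)$ is single-valued, extends holomorphically to $(\C^\times)^k$, and is homogeneous of degree $\delta(\xi)+c_\gamma$.
\item For $w'\in N'$ and $e\in\Z_{\geq0}^k$, the functional $[z^ef_\gamma(w'\otimes-)]$ vanishes on $K_1+\cdots+K_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element of $E$ that vanishes at one point for all $\xi$ is zero, by the $L(-1)$-derivative property. We can therefore choose homogeneous decomposable $\xi_1,\ldots,\xi_m\in N'\otimes X^{\otimes k}\otimes N$ such that the matrix $\mathsf M=(\Psi_\beta(\xi_\gamma))_{\beta,\gamma}$ has nonzero determinant.

A deck transformation multiplies the column $\Psi=(\Psi_\beta)$ and the matrix $\mathsf M$ on the left by the same constant matrix $\sigma$. It therefore multiplies $\operatorname{adj}(\mathsf M)\Psi$ by $\det\sigma$. The group $H_1(\Omega,\Z)$ is freely generated by loops around the hyperplanes $z_i=0$ and $z_i=z_j$. By (C2), the character $\det\sigma$ has finite order on each of these loops. Hence there are rational exponents for which
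$$
 \rho=\prod_iz_i^{u_i}\prod_{i<j}(z_i-z_j)^{v_{ij}}
$$
has the inverse character. Put $(g_{\gamma\beta})=\rho\operatorname{adj}(\mathsf M)$. Then each $f_\gamma(\xi)$ is single-valued on $\Omega$. It is homogeneous by (C1), with $c_\gamma=\deg\rho+\sum_{\eta\neq\gamma}\delta(\xi_\eta)$.

We are free to increase the exponents of $\rho$ by integers. In the expansions (C2), the exponents of the entries of $\mathsf M$ are bounded below. At $z_i=z_j$, the exponents of $\Psi_\beta(\xi)$ are bounded below uniformly for $\xi\in N'\otimes X_0^{\otimes k}\otimes N$. We choose $u_i$ and $v_{ij}$ so large that the $g_{\gamma\beta}$ have only nonnegative exponents at $z_i=0$, and all these $f_\gamma(\xi)$ have only nonnegative exponents at $z_i=z_j$.

The Laurent coefficients of $f_\gamma(\xi)$ at $z_i=z_j$ are holomorphic in the coordinates $z_l$, $l\neq i$. The negative ones vanish when these coordinates have distinct absolute values, and hence vanish identically. Thus $f_\gamma(\xi)$ extends to $(\C^\times)^k$ outside a subset of codimension two, and then everywhere by Hartogs' theorem. This proves (a).

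For (b), fix $i$, the vector $w'$ and the vectors $a_l$ with $l\neq i$. Fix also the coordinates $z_l$, $l\neq i$, with distinct absolute values. On a branch near $z_i=0$ we have
$$
 z^eg_{\gamma\beta}=\sum_{u\geq0}g_{\beta,u}z_i^u,
 \qquad
 \Psi_\beta=\sum_u\psi_\beta(\Y_u(a,w))z_i^u,
$$
where $a=a_i$. Suppose that $w\otimes a(n)$ has degree $\mu$. The coefficient of $z_i^n$ in $z^ef_\gamma$ is
$$
 \sum_\beta\sum_{u\leq n}g_{\beta,n-u}\,\psi_\beta(\Y_u(a,w))
 =\Lambda_\mu\bigl(T(w\otimes a(n))\bigr),
$$
where $\Lambda_\mu$ is the functional on $H_\mu$ given by
$$
 \Lambda_\mu\Big(\sum_{\nu\leq\mu}x_\nu\Big)
 =\sum_\beta\sum_{\nu\leq\mu}g_{\beta,\mu-\nu}\,\psi_\beta(x_\nu),
 \qquad x_\nu\in(X\boxtimes N)_\nu.
$$
This functional does not depend on $w$, $a$ or $n$. So extracting coefficients in $z_i$ annihilates $\ker T$. By continuity, this holds for all values of the other coordinates in $\C^\times$. Taking Laurent coefficients in those coordinates shows that the functional in (b) vanishes on $K_i$.
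\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Put $C=\max_\gamma c_\gamma$ and fix $q$. We claim that every nonzero finite-dimensional graded subspace $W\subseteq N$ satisfies
\begin{equation}\label{eq:lower}
 |Q_k(W)|\geq\frac{r\,q^C}{(1-q)^k}\,|W|.
\end{equation}

Choose a homogeneous basis $w_1,\ldots,w_D$ of $W$ with nondecreasing weights. Choose $w'_j\in N'$ of weight $\wt w_j$ with $\langle w'_j,w_l\rangle=\delta_{jl}$. Let $f_{\gamma,j}$ be the restriction of $f_\gamma(w'_j\otimes-)$ to $X_0^{\otimes k}\otimes W$.

The matrix $(g_{\gamma\beta})$ is invertible. By Lemma~\ref{lem:rank}, the maps $f_{\gamma,j}$ with $j\leq p$ therefore span a $\mathbb K$-space of dimension at least $rp$. We can thus build a $\mathbb K$-independent family in $D$ steps, adding at step $p$ exactly $r$ maps $f_{\gamma,j}$ with $j\leq p$.

For $f_{\gamma,j}$ in this family and $e\in\Z_{\geq0}^k$, consider the functionals $[z^ef_{\gamma,j}]$. They are linearly independent over $\C$, since a relation among them would be a relation among the $f_{\gamma,j}$ with polynomial coefficients. By Lemma~\ref{lem:normalization}, they descend to $Q_k(W)$, and $[z^ef_{\gamma,j}]$ is supported in the single degree $\wt w_j+c_\gamma+\sum_ie_i$. For a map added at step $p$, this degree is at most $\wt w_p+C+\sum_ie_i$. Summing over $p$ and $e$ gives \eqref{eq:lower}.

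Now apply Lemma~\ref{lem:plunnecke} to $N_0=\bigoplus_{\lambda\leq L}N_\lambda$, where $L\geq h_N$. For the resulting subspace $W$, the estimates \eqref{eq:H} and \eqref{eq:lower} give
$$
 \frac{r\,q^C}{(1-q)^k}\leq\frac{|Q_k(W)|}{|W|}
 \leq\left(\frac{\ch(X\boxtimes N)(q)}{(1-q)\,|N_0|}\right)^k.
$$
The powers of $1-q$ cancel. As $L\to\infty$ we have $|N_0|\to\ch N(q)$, and \eqref{eq:growth} follows.
\end{proof}

\section{The module of minimal conformal weight}\label{sec:minimal}

Put $c_{\mathrm{eff}}(A)=c-24h_{\min}$. Let $m_j$ be the dimension of the weight-$h_{\min}$ subspace of $M_j$. Thus $m_j>0$ exactly when $h_{M_j}=h_{\min}$. By \eqref{eq:S},
\begin{equation}\label{eq:phi}
 \varphi(M_i):=\lim_{t\downarrow0}e^{-\pi c_{\mathrm{eff}}(A)/(12t)}\ch M_i(e^{-2\pi t})
 =\sum_jS_{ij}m_j.
\end{equation}
These limits are nonnegative, and they are not all zero because $S$ is invertible. We extend $\varphi$ additively to $\Rep(A)$.

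\begin{proof}[Proof of Theorem~\ref{thm:PF}]
Let $X,N$ be irreducible. Letting $q\uparrow1$ in Proposition~\ref{prop:growth} gives $\varphi(X\boxtimes N)\geq r_k^{1/k}\varphi(N)$ for all $k\geq2$. By Lemma~\ref{lem:powers},
\begin{equation}\label{eq:super}
 \varphi(X\boxtimes N)\geq\FP(X)\,\varphi(N).
\end{equation}
On the other hand, Frobenius reciprocity gives
\begin{align*}
 \sum_N\FP(N)\,\varphi(X\boxtimes N)
 &=\sum_P\FP(X'\boxtimes P)\,\varphi(P)\\
 &=\FP(X)\sum_P\FP(P)\,\varphi(P),
\end{align*}
where $N$ and $P$ run over the irreducible modules. So equality holds in \eqref{eq:super} for every $N$. Taking $N=A$, we obtain
$$
 \varphi(X)=\FP(X)\,\varphi(A).
$$
In particular $\varphi(A)>0$, and (iii) follows.

By \eqref{eq:o}, the vector $(\varphi(M_i))_i$ is a multiple of the column of $S$ with index $o$. The columns of $S$ are independent, so \eqref{eq:phi} forces $m_j=0$ for $j\neq o$. Moreover $S_{io}=\varphi(M_i)/m_o>0$. This proves (i).

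For (ii), let $B\subseteq A\otimes A$ be the fixed-point subalgebra of the transposition. It is strongly rational by \cite{Miyamoto,CM}. Its graded dimension lies between $\frac12(\ch A)^2$ and $(\ch A)^2$. Since $\varphi$ is positive on the vacuum modules of both $A$ and $B$, we get $c_{\mathrm{eff}}(B)=2c_{\mathrm{eff}}(A)$. Thus the minimal weight for $B$ is $2h_O$.

The symmetric and antisymmetric parts of $O\otimes O$ are nonisomorphic irreducible $B$-modules \cite{DM,DY}. If $m_o\geq2$, both have lowest weight $2h_O$. This contradicts (i) for $B$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:positive}]
Since $h_A=0$, Theorem~\ref{thm:PF} shows that each of (c) and (d) is equivalent to $O\cong A$. So is (b), because $\FP$ is the only positive character of the fusion ring. If $O\cong A$, then (a) follows from \eqref{eq:global}.

Conversely, assume (a). By \eqref{eq:global}, $d_O^2=S_{0o}^2/S_{00}^2=1$. Hence $\FP O=|d_O|=1$, and $O$ is a simple current with $h_O\leq0$. Every nonvacuum simple current has positive lowest weight \cite[Theorem~3]{DSW}, so $O\cong A$.
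\end{proof}

For holomorphic $A$, the next statement is M\"oller's conjecture \cite[Conjecture~1.1]{Moeller}, proved in \cite[Corollary~5.5]{DSW}.

\begin{corollary}\label{cor:twisted}
Let $g\neq\id$ be an automorphism of finite order of a strongly rational VOA $A$. Every irreducible $g$-twisted module has lowest conformal weight strictly greater than $h_{\min}$.
\end{corollary}

\begin{proof}
The subalgebra $B=A^{\langle g\rangle}$ is strongly rational \cite{Miyamoto,CM}. Let $O_B$ be its module of minimal weight. By Theorem~\ref{thm:PF}, the ratio $\ch A/\ch B$ has a positive limit. Hence $A$ and $B$ have the same effective central charge and the same minimal weight. It follows that $O_B$ occurs in the untwisted $A$-module $O$.

Let $J\subseteq A$ be an eigenspace of $g$ with eigenvalue different from $1$. It is a simple current for $B$ \cite[Corollary~4.8]{McRorb}. Since $A$ is simple, the vertex operators of $J$ are nonzero on every copy of $O_B$ in a twisted or untwisted $A$-module. Their exponents lie in the single coset $h_{J\boxtimes O_B}-h_J-h_{O_B}+\Z$. The copy in $O$ shows that this coset is $\Z$. In a $g$-twisted module the exponents are not integers, so $O_B$ cannot occur there. Now apply Theorem~\ref{thm:PF}(i) to $B$.
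\end{proof}

\section{The spin--statistics theorem}\label{sec:spin}

We now allow $V=\bigoplus_{n\in\frac12\Z_{\geq0}}V_n$ with $V_0=\C\one$, and impose no relation between weight and parity. Define an automorphism $\kappa$ by
$$
 \kappa(v)=(-1)^{|v|}e^{2\pi iL(0)}v.
$$
The spin--statistics rule says that $\kappa=\id$. If $V$ is integer-graded, $\kappa$ is the parity automorphism.

\begin{theorem}\label{thm:half}
Suppose that $V$ is simple and that its subalgebra $U$ of even vectors of integer weight is strongly rational. Then the quantum dimensions of the irreducible untwisted $V$-modules exist. If $\kappa\neq\id$, then conclusions \textup{(i)--(iii)} of Theorem~\ref{thm:main} hold, with ``$\kappa$-twisted'' in place of ``parity-twisted''.
\end{theorem}

\begin{proof}
Decompose $V=\bigoplus_{g\in\Gamma}V^g$ into nonzero pieces, where $\Gamma$ is a subgroup of $\Z_2\times\Z_2$. For $g=(p,\epsilon)$, the piece $V^g$ has parity $p$ and weights in $\epsilon/2+\Z$. By \cite[Theorem~3.2 and Corollary~4.8]{McRorb}, the $V^g$ are simple currents for $U$ with $V^g\boxtimes V^h\cong V^{g+h}$. The self-braiding of $V^g$ is $(-1)^p$ and its twist is $(-1)^\epsilon$. As in \cite{DSW}, the identity $c_{J,J}d_J=\theta_J$ of \cite[Corollary~2.8]{CKL} gives
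\begin{equation}\label{eq:sign}
 d_{V^g}=(-1)^{p+\epsilon}=\kappa|_{V^g}.
\end{equation}

For an irreducible $U$-module $P$, let $\mu_P(g)=\pm1$ be its monodromy with $V^g$. The characters $\mu_P$ grade $\Rep(U)$ by the dual group of $\Gamma$. The grading is faithful because the braiding is nondegenerate. Its neutral component $\Cat_0$ contains all the $V^g$. The induced module
$$
 \Ind(P)=\bigoplus_{g\in\Gamma}V^g\boxtimes P
$$
is a $V$-module twisted by the automorphism that acts on $V^g$ as $\mu_P(g)$, see \cite{CKM,McRtw}. In particular, it is untwisted when $P\in\Cat_0$.

The group $\Gamma$ acts freely on the simple objects of $\Cat_0$. Indeed, fusion with $V^g$ changes the sign of the twist if $\epsilon=1$, and changes the sign of the categorical dimension if $g=(1,0)$. Hence $\Ind(P)$ is irreducible for every simple $P\in\Cat_0$.

Conversely, an irreducible untwisted $V$-module contains an irreducible $U$-submodule $P$ of pure parity. Then $P\in\Cat_0$, and Frobenius reciprocity identifies the module with $\Ind(P)$ up to parity reversal. So the irreducible untwisted modules, up to parity reversal, correspond to the $\Gamma$-orbits of simple objects of $\Cat_0$.

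Theorem~\ref{thm:PF}(iii), applied to $U$, now gives $\qdim_V\Ind(P)=\FP P$. The components of a faithful grading have equal Frobenius--Perron dimensions \cite[Theorem~3.5.2]{EGNO}. Therefore
\begin{equation}\label{eq:glob}
 \glob(V)=\frac{\FP\Cat_0}{|\Gamma|}=\frac{\FP\Rep(U)}{|\Gamma|^2}.
\end{equation}

Assume from now on that $\kappa\neq\id$. Let $O$ be the $U$-module of minimal weight. The Hopf link invariant of $V^g$ and $O$ is $\mu_O(g)d_{V^g}d_O$. Thus \eqref{eq:o} reads
$$
 1=\FP V^g=\mu_O(g)\,d_{V^g}.
$$
By \eqref{eq:sign}, the module $\Ind(O)$ is $\kappa$-twisted and $O\notin\Cat_0$. Its lowest weight is $h_O$. Every untwisted module is a sum of simple objects of $\Cat_0$, and these have lowest weight greater than $h_O$ by Theorem~\ref{thm:PF}(i). This proves (i).

If $\glob(V)$ were rational, then $\Rep(U)$ would be pseudo-unitary by \eqref{eq:glob}. All its categorical dimensions would be positive by Corollary~\ref{cor:positive}, contrary to \eqref{eq:sign}. This proves (ii).

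By (ii), some simple $P\in\Cat_0$ has $\FP P\notin\{1,\sqrt2\}$. A Frobenius--Perron dimension below $2$ has the form $2\cos(\pi/n)$ with $n\geq3$ \cite[Corollary~3.3.16]{EGNO}. Hence $\FP P\geq(1+\sqrt5)/2$. The modules $V$ and $\Ind(P)$ alone contribute at least $1+(3+\sqrt5)/2$ to $\glob(V)$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:descent}, Theorem~\ref{thm:half} applies to $V$. It remains to check the case of equality. The VOSA $L_1(\mathfrak{osp}(1|2))$ is strongly rational, with even part $L_1(A_1)\otimes L(-3/5,0)$, see \cite[Remark~6.1]{DSW}. This even part has four irreducible modules of Frobenius--Perron dimension $1$ and four of dimension $(1+\sqrt5)/2$. Formula \eqref{eq:glob} with $|\Gamma|=2$ gives global dimension $(5+\sqrt5)/2$.
\end{proof}

\begin{remark}
Twisted modules are needed in Theorem~\ref{thm:main}(i). The irreducible untwisted modules of $L_1(\mathfrak{osp}(1|2))$ have lowest weights $0$ and $1/5$, and the negative weight $-1/20$ occurs only in the parity-twisted sector. Rationality is needed as well. The symplectic fermion VOSAs \cite{Abe} satisfy all the other hypotheses and have nonzero odd part, but they have only one irreducible untwisted module up to parity reversal.
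\end{remark}

\end{document}
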